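# Complex Powers of Non-Local Screenings and the Boundary Sinh-Gordon Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Gaussian multiplicative chaos of the free field on the circle together with the chaos of the opposite field. Their total masses correspond to two non-local screening operators for a negative definite lattice, and only finitely many of their positive integer moments exist. We continue the Selberg-type integrals for these moments analytically in the number of screenings, and we prove that the continuation computes the true complex moments. This determines the joint law of the two masses, at all subcritical couplings and at the critical one, as conjectured by Cao and Le Doussal. We then prove that the partition function of the boundary sinh-Gordon model on the disc is the Wronskian of Al. Zamolodchikov's generalized Mathieu equation, and we obtain the exact free energy of the model.

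**Contents.** 1 Introduction · 2 Preliminaries on Jack polynomials · 3 Preliminaries on multiplicative chaos · 4 Analytical continuation in the number of screenings · 5 The joint law · 6 The generalized Mathieu equation · 7 Consequences

## 1 Introduction

Let $0<g<1$, let $\xi_1,\xi_2,\dots$ be independent standard complex Gaussian variables, and write $z=e^{i\theta}$. The free field

$$\varphi(\theta)=\sqrt g\,\sum_{k\ge1}\frac{\xi_kz^k+\bar\xi_kz^{-k}}{\sqrt k}$$

has covariance $-2g\log|z-z'|$. To $\pm\varphi$ we associate the chaos measures $:\!e^{\pm\varphi}\!:d\theta/2\pi$, their total masses $M_\pm$, and the normalized masses $Y_\pm=\Gamma(1-g)M_\pm$. In the theory of vertex algebras, $M_\pm$ correspond to the non-local screening operators of two opposite vectors of norm $-2g$. The moment $\mathbb E[M_+^nM_-^l]$ is the integral of $\prod_{i<j}|z_i-z_j|^{m_{ij}}$ over a torus, where $m_{ij}=-2g$ for equal signs and $m_{ij}=2g$ for opposite signs. It converges only for $n,l<1/g$, which is the *subpolar* range of [Len, FL]. So these moments cannot determine the law.

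The law of a single mass was predicted by Fyodorov and Bouchaud [FB] and established by Remy [Rem], with a second proof in [CN]. For the pair, Cao and Le Doussal [CL] evaluated the integer moments with Jack polynomials and replaced $n,l$ formally by complex numbers. In our normalization their conjecture reads

$$\mathbb E\big[Y_+^sY_-^t\big]=\Gamma(1-gs)\,\Gamma(1-gt)\sum_\lambda\prod_{(i,j)\in\lambda}\frac{j-1+g(i-1-s)}{j+g(i-s)}\cdot\frac{j-1+g(i-1-t)}{j+g(i-t)},\tag{1.1}$$

where $\lambda$ runs over all partitions. Our first aim is to prove (1.1) for $\operatorname{Re}s,\operatorname{Re}t<1/g$ (Theorem 5.1).

Our second aim concerns the boundary sinh-Gordon model. This is a free boson on the unit disc with a $\cosh$ potential on the boundary. With a charge $\nu$ inserted at the centre, its partition function is

$$Z(\mu,\nu)=\int_{\mathbb R}e^{\nu c}\;\mathbb E\exp\big(-\mu e^{c}Y_+-\mu e^{-c}Y_-\big)\,dc,\qquad\mu>0.\tag{1.2}$$

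We prove (Theorem 6.4) that $Z(\mu,\nu)$ is the Wronskian of the two normalized decaying solutions of

$$\psi''(y)=\big(p^2+e^{y}+g^2\mu^2e^{-gy}\big)\psi(y),\qquad p=g\nu/2.\tag{1.3}$$

This equation is due to Al. Zamolodchikov [Zam]. In the physics literature its link with (1.2) rests on a formal continuation from imaginary coupling, see [FaL].

The method resembles that of Flandoli and Lentner [FL, Section 4]. They continue products of screenings beyond the subpolar range in two ways: by evaluating Selberg integrals against Jack polynomials, and by a recursion obtained from integration by parts. They keep the number of screenings fixed and vary the exponents. We also use Jack polynomials and a recursion, but vary the number of screenings as well.

The recursion depends polynomially on this number. It can be derived directly for a complex power $M_+^s$, where no integral formula is available, and its solution is unique. Hence the Jack evaluation, which is valid for positive lattices and integer powers, gives the whole Wiener chaos expansion of $M_+^s$. Formula (1.1) is then Parseval's identity.

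Three consequences follow in Section 7:

- Both theorems hold at the critical coupling $g=1$, where (1.3) is the modified Mathieu equation.
- As $\mu\to\infty$ we have $Z\sim2\pi\sqrt g\,\exp\big(-f_g\,(g\mu)^{1/(1+g)}\big)$ with an explicit free energy $f_g$.
- The zeros of $Z$ in $\nu$ are purely imaginary and are given by the spectrum of (1.3).

We now discuss the background. For imaginary coupling, which is the boundary sine-Gordon model, the partition function is a convergent power series. Fendley, Lesage and Saleur [FLS] evaluated it with Jack polynomials, and [DT, BLZ] identified it with a spectral determinant. This is the origin of the ODE/IM correspondence; see [MR] for recent rigorous work. For real coupling there is no such series.

The exact results known for real chaos on the circle [Rem, CN, RZ] concern a single exponential, that is, Liouville theory. For the sinh-Gordon model with a bulk potential there is a construction on the cylinder [GGV], and there are bounds on the free energy [BOW]. To our knowledge, neither (1.1) nor the Wronskian formula has been proved before, apart from degenerate cases such as Example 5.2. The recursion we use is the standard Virasoro constraint, and its Jack solution also occurs as a vacuum matrix element of the reflection operator in [MO].

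Cao and Le Doussal use (1.1) at $g=1$ to predict the joint limit law of the maximum and minimum of the regularized field. We prove the formula at $g=1$, but we do not address the convergence of the extremes. We also make no claim about the model with a bulk potential.

Sections 2 and 3 collect the known results we need. In Section 4 we derive and solve the recursion, and in Section 5 we prove (1.1). In Section 6 we recover the same sum over partitions from equation (1.3). Section 7 contains the consequences.

## 2 Preliminaries on Jack polynomials

### 2.1 Definition and properties

Let $b$ be an indeterminate. We consider polynomials in $x_1,x_2,\dots$ with $\deg x_k=k$, and we identify them with symmetric functions by letting $x_k$ be $b$ times the $k$-th power sum. For multi-indices $\alpha,\beta$ put

$$\langle x^\alpha,x^\beta\rangle=\delta_{\alpha\beta}\prod_k\alpha_k!\,(bk)^{\alpha_k}.\tag{2.1}$$

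This is the Jack scalar product with parameter $1/b$. The Jack functions $P_\lambda$ form an orthogonal basis over $\mathbb C(b)$, and $Q_\lambda=P_\lambda/\langle P_\lambda,P_\lambda\rangle$ is the dual basis. We set

$$r_\lambda(s)=\prod_{(i,j)\in\lambda}\frac{j-1+b(s-i+1)}{j+b(s-i)}.\tag{2.2}$$

For $b=-g$, the product in (1.1) is $r_\lambda(s)r_\lambda(t)$.

For $b>0$, let $[\,\cdot\,]_n$ denote the average over the $n$-torus for the probability density proportional to $\prod_{i<j}|z_i-z_j|^{2b}$. We use two facts from [Mac, Section VI.10], for irrational $b>0$. They are the Cauchy identity

$$\exp\Big(\sum_k\frac{x_k}k\,(z_1^k+\dots+z_n^k)\Big)=\sum_\lambda Q_\lambda(x)\,P_\lambda(z_1,\dots,z_n)\tag{2.3}$$

and the orthogonality relation

$$\big[P_\lambda(z)P_\kappa(z^{-1})\big]_n=\delta_{\lambda\kappa}\,\langle P_\lambda,P_\lambda\rangle\,r_\lambda(n).\tag{2.4}$$

### 2.2 Integer powers of a screening

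Let $\bar x_1,\bar x_2,\dots$ be a second set of variables, and put

$$h(z)=\sum_{k\ge1}\frac{x_kz^k+\bar x_kz^{-k}}k.$$

We extend (2.1) to polynomials in $x,\bar x$ by taking the tensor product of two copies.

**Definition 2.1.** For $d\ge0$ let

$$J_d(s,b)=\sum_{|\lambda|=d}r_\lambda(s)\,P_\lambda(x)\,Q_\lambda(\bar x).$$

This is a polynomial of bidegree $(d,d)$ in $(x,\bar x)$ with coefficients in $\mathbb C(s,b)$.

Applying (2.3) twice and then (2.4) gives, for $n\in\mathbb N$ and irrational $b>0$,

$$\big[e^{h(z_1)+\dots+h(z_n)}\big]_n=\sum_{d\ge0}J_d(n,b).\tag{2.5}$$

Since $\langle P_\lambda,P_\lambda\rangle\langle Q_\lambda,Q_\lambda\rangle=1$, we also have the identity of rational functions

$$\big\langle J_d(s,b),J_d(t,b)\big\rangle=\sum_{|\lambda|=d}r_\lambda(s)\,r_\lambda(t).\tag{2.6}$$

## 3 Preliminaries on multiplicative chaos

### 3.1 The chaos measure

Let $\varphi_N$ be the $N$-th partial sum of $\varphi$. The measures $\exp(\varphi_N-\frac12\mathbb E\varphi_N^2)\,d\theta/2\pi$ form a martingale. For $g<1$ they converge weakly, almost surely, to a measure $M$ without atoms, and their integrals against continuous functions converge in $L^1$ [RV]. Adding a real trigonometric polynomial $h$ to $\varphi$ replaces $M$ by $e^hM$. The total mass of $M$ is $M_+$.

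**Theorem 3.1** ([Rem]). *For $\operatorname{Re}s<1/g$ we have $\mathbb E[Y_\pm^s]=\Gamma(1-gs)$.*

We need a smooth regularization that is also a martingale. Put $a_k=\sqrt{gk}\,\xi_k$, so that $\varphi$ is the series $h$ evaluated at $x_k=a_k$. Realize $a_k$ as $B_k(1)$ for independent complex Brownian motions with $\mathbb E|B_k(u)|^2=gku$.

For $\rho<1$, let $\varphi^\rho$ be the smooth field obtained by replacing each $a_k$ with $B_k(\rho^k)$. Its covariance is

$$C_\rho(z,z')=-g\log(1-\rho z/z')-g\log(1-\rho z'/z).$$

The measure $M^\rho=\exp(\varphi^\rho-\frac12\mathbb E(\varphi^\rho)^2)\,d\theta/2\pi$ is the conditional expectation of $M$ given the paths $B_k$ up to the times $\rho^k$. Martingale convergence, the conditional Jensen inequality and Theorem 3.1 now give the following.

**Lemma 3.2.** *Along any sequence $\rho\uparrow1$, the measures $M^\rho$ converge weakly to $M$ almost surely. Each negative moment of their total mass is bounded uniformly in $\rho$.*

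### 3.2 Wiener chaos expansion

For $s<0$ and a real trigonometric polynomial $h$ as in Section 2.2, put

$$G_s(x,\bar x)=\mathbb E\Big[\Big(\int e^h\,dM\Big)^s\Big].$$

Derivatives in $x_k$ and $\bar x_k$ are Wirtinger derivatives. Every derivative of the integrand is locally bounded by a constant times $M_+^s$. So $G_s$ is smooth, and its Taylor coefficients at $0$ are analytic in $s<0$.

We write $G_s$ also for the Taylor series. By rotation invariance, $G_s=\sum_dG_{s,d}$ with $G_{s,d}$ of bidegree $(d,d)$. By the reflection $\theta\mapsto-\theta$, each $G_{s,d}$ is symmetric under $x\leftrightarrow\bar x$.

**Lemma 3.3.** *For $s,t<0$, with the form (2.1) taken at $b=-g$, we have*

$$\mathbb E\big[M_+^sM_-^t\big]=\sum_{d\ge0}\langle G_{s,d},G_{t,d}\rangle.$$

*Proof.* The variable $M_+^s$ lies in $L^2$, so it has an expansion in the Wick monomials $:\!a^\alpha\bar a^\beta\!:$, see [Jan]. The expectation of such a monomial after the shift $\varphi\mapsto\varphi+h$ is $x^\alpha\bar x^\beta$. By the Cameron–Martin formula this shifted expectation is continuous on $L^2$. Hence the coefficients of the expansion are those of $G_s$.

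The monomials are orthogonal, with squared norms $\prod_k\alpha_k!\,\beta_k!\,(gk)^{\alpha_k+\beta_k}$. The expansion of $M_-^t$ arises from that of $M_+^t$ by $a\mapsto-a$. In Parseval's identity this sign turns each factor $gk$ into $bk$. ∎

## 4 Analytical continuation in the number of screenings

We derive one recursion twice: for integer powers and $b>0$, and for negative powers and $b=-g$. Put

$$D_k=k\,\partial_{x_k},\qquad D_{-k}=k\,\partial_{\bar x_k}\quad(k\ge1),\qquad D_0=s.$$

For $m\ge1$ define

$$\mathcal L_m=\big(m+b(s-m)\big)D_m+b\sum_{k=1}^{m-1}D_kD_{m-k}+\sum_{k\ge1}\big(x_kD_{m+k}-\bar x_kD_{m-k}\big).$$

Both derivations use the polynomial

$$\omega_m(z,z')=\frac{(z^m-z'^m)(z+z')}{z-z'}=z^m+z'^m+2\sum_{k=1}^{m-1}z^kz'^{\,m-k}.\tag{4.1}$$

### 4.1 Recursion for integer powers

**Lemma 4.1.** *The identity $\mathcal L_m\sum_dJ_d(s,b)=0$ holds over $\mathbb C(s,b)$.*

*Proof.* Let $s=n\in\mathbb N$ and let $b>1$ be irrational. Put $\pi_k=\sum_iz_i^k$ and $H=\sum_ih(z_i)$. For every $k\in\mathbb Z$, the operator $D_k$ acts on $e^H$ as multiplication by $\pi_k$. The integral over the torus of

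$$\sum_iz_i\partial_{z_i}\Big(z_i^m\,e^H\prod_{j<l}|z_j-z_l|^{2b}\Big)$$

vanishes. Since $z\partial_z\log|z-z'|^{2b}=b\,\frac{z+z'}{z-z'}$, this says

$$\Big[\Big(m\pi_m+b\sum_{i<j}\omega_m(z_i,z_j)+\sum_k(x_k\pi_{m+k}-\bar x_k\pi_{m-k})\Big)e^H\Big]_n=0.$$

By (4.1),

$$\sum_{i<j}\omega_m(z_i,z_j)=(n-m)\pi_m+\sum_{k=1}^{m-1}\pi_k\pi_{m-k}.$$

Together with (2.5), this proves the claim at these pairs $(n,b)$. They are Zariski dense, and each coefficient of the claimed identity is a rational function. ∎

### 4.2 Recursion for negative powers

**Lemma 4.2.** *For $s<0$ and $b=-g$ we have $\mathcal L_mG_s=0$.*

*Proof.* Put $\hat M_k=\int z^ke^h\,dM$, and define $\hat M_k^\rho$ in the same way from $M^\rho$. Differentiating under the expectation gives

$$D_kG_s=s\,\mathbb E\big[\hat M_0^{s-1}\hat M_k\big]\qquad(k\in\mathbb Z),\tag{4.2}$$

$$(D_kD_l-D_{k+l})G_s=s(s-1)\,\mathbb E\big[\hat M_0^{s-2}\hat M_k\hat M_l\big]\qquad(k,l\ge1).\tag{4.3}$$

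The density of $M^\rho$ is smooth, so integration by parts on the circle gives

$$m\hat M^\rho_m+\sum_k\big(x_k\hat M^\rho_{m+k}-\bar x_k\hat M^\rho_{m-k}\big)+\int z^m\,(z\partial_z\varphi^\rho)\,e^h\,dM^\rho=0.$$

We multiply by $s(\hat M_0^\rho)^{s-1}$ and take expectations. In the last term we apply Gaussian integration by parts to $z\partial_z\varphi^\rho$. The function $z\partial_zC_\rho$ is antisymmetric in $z,z'$, and in particular it vanishes at $z=z'$. So the last term becomes

$$\frac{s(s-1)}2\,\mathbb E\Big[(\hat M_0^\rho)^{s-2}\iint(z^m-z'^m)\,z\partial_zC_\rho(z,z')\;e^{h(z)+h(z')}\,dM^\rho\,dM^\rho\Big].$$

We have $|z\partial_zC_\rho|\le4g/|z-z'|$, so the kernel $(z^m-z'^m)\,z\partial_zC_\rho$ is bounded uniformly in $\rho$. It converges to $b\,\omega_m$, uniformly away from the diagonal. The diagonal has measure zero for $M\otimes M$, because $M$ has no atoms. By Lemma 3.2 the double integral therefore converges almost surely.

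Every integrand that occurs is bounded by a constant times the $s$-th power of the total mass of $M^\rho$. By Lemma 3.2 these powers are bounded in $L^2$, so we may pass to the limit under the expectation. By (4.1)–(4.3), the last term tends to

$$b(s-1)D_mG_s+b\sum_{k=1}^{m-1}(D_kD_{m-k}-D_m)G_s.$$

By (4.2), the other terms tend to $mD_mG_s+\sum_k(x_kD_{m+k}-\bar x_kD_{m-k})G_s$. The sum of these limits is $\mathcal L_mG_s$. ∎

### 4.3 Solving the recursion

**Lemma 4.3.** *Fix a number $b\neq0$ and $d\ge0$. For all sufficiently large $|s|$ the following hold.*

1. *The coefficients of $J_0,\dots,J_d$ are regular at $(s,b)$.*
2. *Let $F=\sum_eF_e$, with $F_e$ of bidegree $(e,e)$, be annihilated by all $\mathcal L_m$. Then $F_e=F_0\,J_e(s,b)$ for $e\le d$.*

*Proof.* Write $\mathcal L_m=A_m-\sum_k\bar x_kD_{m-k}$. The operator $A_m$ involves only the variables $x$, and each $\bar x_kD_{m-k}$ strictly raises the degree in $\bar x$. So the part of $\mathcal L_mF=0$ of degree $e$ in $\bar x$ expresses $A_mF_e$ linearly through $F_0,\dots,F_{e-1}$. The coefficients are polynomial in $s$ and $b$.

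Now $A_m$ is $bs\,D_m$ plus an operator independent of $s$. On polynomials of degree $e\ge1$ in $x$, the map $f\mapsto(D_mf)_{m\le e}$ is injective. Hence $f\mapsto(A_mf)_{m\le e}$ is injective for large $|s|$. By Cramer's rule it has a left inverse whose entries are rational in both parameters and regular at $(s,b)$.

By induction on $e$, the component $F_e$ is determined by $F_0$. Applied to the identity of Lemma 4.1, the same left inverse shows that $J_e$ is regular at $(s,b)$. So $F_0J_e(s,b)$ satisfies the equations that determine $F_e$. ∎

Combining this with Lemma 4.2, we obtain the Wiener chaos expansion of $M_+^s$.

**Corollary 4.4.** *For each $d$ and all sufficiently negative $s$, we have $G_{s,d}=\mathbb E[M_+^s]\;J_d(s,-g)$.*

For rational $g$, individual Jack functions may have poles at $b=-g$. Lemma 4.3 shows that these poles cancel in $J_d$.

## 5 The joint law

From now on $r_\lambda$ is taken at $b=-g$.

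**Theorem 5.1.** *Let $0<g<1$ and $\operatorname{Re}s,\operatorname{Re}t<1/g$. Then $Y_+^sY_-^t$ is integrable, the series in (1.1) converges absolutely, and (1.1) holds.*

*Proof.* Fix $d$. By Corollary 4.4 and (2.6),

$$\langle G_{s,d},G_{t,d}\rangle=\mathbb E[M_+^s]\;\mathbb E[M_+^t]\sum_{|\lambda|=d}r_\lambda(s)\,r_\lambda(t)$$

for all sufficiently negative $s$ and $t$. Both sides are analytic in $s,t<0$, so the equality holds there. We sum over $d$ and use Lemma 3.3 and Theorem 3.1. This proves (1.1) for real $s,t<0$. All terms are then positive, so the series converges absolutely.

Next let $s$ range over a compact subset of $\{\operatorname{Re}s<1/g\}$. The factor of $r_\lambda(s)$ at the box $(i,j)$ is

$$\frac{c-gs}{c-gs+1+g},\qquad c=j-1+g(i-1).$$

Its denominator does not vanish. As $c\to\infty$, the logarithm of its modulus is

$$-\frac{1+g}c+\frac{(1+g)(1+g-2g\operatorname{Re}s)}{2c^2}+O(c^{-3}).$$

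Choose $s_0<0$ smaller than all the values $\operatorname{Re}s$. Then the modulus is at most the corresponding factor of $r_\lambda(s_0)$, except at finitely many boxes. Hence $|r_\lambda(s)|\le C\,r_\lambda(s_0)$ with $C$ independent of $\lambda$. It follows that the right side of (1.1) converges absolutely and is holomorphic for $\operatorname{Re}s,\operatorname{Re}t<1/g$.

Finally, by Landau's theorem, a finite abscissa of convergence of the Mellin transform of a positive measure is a singular point of that transform. We apply this in $s$ for fixed real $t<0$, and then in $t$ for fixed real $s<1/g$. It shows that the left side is finite for real $s,t<1/g$. The left side is therefore holomorphic on the whole domain, and the two sides agree. ∎

**Example 5.2.** For $s=1$, only partitions with at most one row contribute. Gauss's summation formula gives

$$\mathbb E\big[M_+M_-^t\big]=\frac{\Gamma(1-gt)}{\Gamma(1-g)^t}\cdot\frac{\Gamma(1+2g)\,\Gamma(1+g-gt)}{\Gamma(1+g)\,\Gamma(1+2g-gt)}.$$

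By Girsanov's theorem, the left side is the $t$-th moment of $\int|1-z|^{2g}\,dM$. We recover the formula for this moment found in [Rem].

## 6 The generalized Mathieu equation

### 6.1 Definition and properties

In this section $g>0$ is arbitrary unless stated otherwise. Equation (1.3) has unique solutions $\chi_\pm$ with

$$\chi_+(y)\sim\sqrt\pi\,e^{-y/4}\exp\big(-2e^{y/2}\big)\qquad(y\to+\infty),$$

$$\chi_-(y)\sim\sqrt{\pi/\mu}\;e^{gy/4}\exp\big(-2\mu e^{-gy/2}\big)\qquad(y\to-\infty),$$

and these asymptotics may be differentiated once [Olv, Chapter 6]. The solutions are given by locally uniformly convergent Volterra series. They are therefore entire in $p^2$ and continuous in $(g,\mu)$. We put

$$W(\mu,\nu)=\chi_+\chi_-'-\chi_+'\chi_-.$$

Let $\nu$ be real. Then $\chi_\pm$ are positive and convex, and $\chi_+'<0<\chi_-'$. We compare them with the Bessel functions

$$\phi_0(y)=2K_{2p}\big(2e^{y/2}\big),\qquad\eta(y)=2K_\nu\big(2\mu e^{-gy/2}\big).$$

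The function $\phi_0$ solves (1.3) without the term in $e^{-gy}$, and $\eta$ solves it without the term $e^y$. They have the asymptotics of $\chi_+$ and $\chi_-$, respectively.

**Lemma 6.1.** *We have $W=\int_{\mathbb R}e^y\chi_+\eta\,dy$.*

*Proof.* The function $\chi_+\eta'-\chi_+'\eta$ has derivative $-e^y\chi_+\eta$, and it tends to $0$ at $+\infty$. At $-\infty$ we have $\eta/\chi_-\to1$ and $\eta'/\chi_-'\to1$. The two terms $\chi_+\chi_-'$ and $-\chi_+'\chi_-$ are positive and have sum $W$. So the function tends to $W$ at $-\infty$. ∎

**Lemma 6.2.** *We have $\chi_+=\sum_{n\ge0}(g\mu)^{2n}\phi_n$ with positive functions $\phi_n$ independent of $\mu$. For $n\ge1$ they satisfy*

$$\phi_n''=(p^2+e^y)\phi_n+e^{-gy}\phi_{n-1}.\tag{6.1}$$

*Moreover $\phi_n/\phi_0\to0$ at $+\infty$ for $n\ge1$, and $\phi_n=O\big(|y|^{n+1}e^{(|p|+ng)|y|}\big)$ at $-\infty$.*

*Proof.* Let $I(y)=I_{2|p|}(2e^{y/2})$, so that $\phi_0I'-\phi_0'I=1$. Define

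$$\phi_n(y)=\int_y^\infty\big(\phi_0(y)I(y')-I(y)\phi_0(y')\big)\,e^{-gy'}\phi_{n-1}(y')\,dy'.$$

The kernel lies between $0$ and $\phi_0(y)I(y')$, since $I/\phi_0$ is positive and increasing. By induction,

$$0<\phi_n\le\phi_0\,\frac{\Omega^n}{n!},\qquad\Omega(y)=\int_y^\infty e^{-gy'}I(y')\phi_0(y')\,dy'.$$

Since $I\phi_0=O(1+|y|)$, the function $\Omega$ tends to $0$ at $+\infty$ and is $O(|y|e^{g|y|})$ at $-\infty$. This gives the stated bounds. Differentiation gives (6.1). The series thus solves (1.3) and is asymptotic to $\phi_0$ at $+\infty$, so it equals $\chi_+$. ∎

### 6.2 The sum over partitions

**Proposition 6.3.** *Let $\nu$ be real and $\tau>|\nu|/2$, and put $s=-\tau-\nu/2$ and $t=-\tau+\nu/2$. Then*

$$\int_0^\infty W(\mu,\nu)\,\mu^{2\tau}\,\frac{2\,d\mu}\mu=\Gamma(-s)\,\Gamma(-t)\,\Gamma(1-gs)\,\Gamma(1-gt)\sum_\lambda r_\lambda(s)\,r_\lambda(t).$$

*Proof.* For integers $k,n\ge0$ and real $c\ge0$ put

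$$U(k,n)=\int_{\mathbb R}\phi_n(y)\,e^{(g\tau+k+ng)y}\,dy,\qquad w(c)=(g\tau+c)^2-p^2=(c-gs)(c-gt).$$

The integrals converge by Lemma 6.2. We use the classical formula

$$\int_0^\infty2K_\nu(2\sqrt\zeta)\,\zeta^{\tau-1}\,d\zeta=\Gamma(\tau+\nu/2)\,\Gamma(\tau-\nu/2).\tag{6.2}$$

It gives $U(k,0)=\Gamma(k-gs)\Gamma(k-gt)$.

We insert Lemma 6.2 into Lemma 6.1 and integrate over $\mu$ first, using (6.2). All terms are positive, so this is permitted. The left side of the proposition becomes

$$\Gamma(-s)\,\Gamma(-t)\sum_{n\ge0}U(1,n)\prod_{i=0}^{n-1}w(ig).\tag{6.3}$$

To compute $U(1,n)$, we integrate (6.1) against $e^{(g\tau+k+ng)y}$. Both $\phi_n$ and $\phi_n''$ are integrable against this weight, so integration by parts produces no boundary terms. We obtain

$$w(k+ng)\,U(k,n)=U(k+1,n)+U(k,n-1)\qquad(n\ge1).$$

Iterating in $k$ up to $N$ leaves the remainder $U(N,n)\big/\prod_{j=k}^{N-1}w(j+ng)$. By (6.2), its denominator is a constant times $\int\phi_0\,e^{(g\tau+N+ng)y}dy$. This grows faster than any exponential in $N$, whereas the part of $U(N,n)$ coming from any half-line $y\le y_0$ grows at most exponentially. Since $\phi_n/\phi_0\to0$ at $+\infty$, the remainder tends to $0$. Hence

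$$U(k,n)=\sum_{l\ge k}\frac{U(l,n-1)}{\prod_{j=k}^{l}w(j+ng)}.$$

We apply this $n$ times and use $U(l,0)=U(1,0)\prod_{j=1}^{l-1}w(j)$. With the convention $\lambda_{n+1}=1$, the $n$-th term of the sum in (6.3) becomes

$$U(1,0)\sum_{\lambda_1\ge\dots\ge\lambda_n\ge1}\frac{\prod_{i=0}^{n-1}w(ig)\;\prod_{j=1}^{\lambda_1-1}w(j)}{\prod_{i=1}^n\prod_{j=\lambda_{i+1}}^{\lambda_i}w(j+ig)}.\tag{6.4}$$

On the other hand,

$$r_\lambda(s)\,r_\lambda(t)=\prod_{(i,j)\in\lambda}\frac{w\big(j-1+(i-1)g\big)}{w(j+ig)}.$$

Here the denominator at the box $(i,j)$ cancels the numerator at the box $(i+1,j+1)$. The numerators that remain belong to the first column and the first row. The denominators that remain belong to the boxes with $\lambda_{i+1}\le j\le\lambda_i$. This is exactly the summand in (6.4). Finally $U(1,0)=\Gamma(1-gs)\Gamma(1-gt)$. ∎

### 6.3 The partition function

In (1.2) we drop the factor containing $Y_-$ for $c>0$, and the factor containing $Y_+$ for $c<0$. Theorem 3.1 then gives

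$$|Z(\mu,\nu)|\le2\mu^{-R}\,\Gamma(R)\,\Gamma(1+gR)\qquad\text{for }R\ge|\operatorname{Re}\nu|,\ R>0.\tag{6.5}$$

The same estimate shows that $Z$ is entire in $\nu$ and continuous in $\mu$.

**Theorem 6.4.** *For $0<g<1$, $\mu>0$ and $\nu\in\mathbb C$, we have $Z(\mu,\nu)=W(\mu,\nu)$.*

*Proof.* Let $\nu,\tau,s,t$ be as in Proposition 6.3. In the variables $\mu e^c$ and $\mu e^{-c}$, the double integral over $\mu$ and $c$ factorizes:

$$\int_0^\infty Z(\mu,\nu)\,\mu^{2\tau}\,\frac{2\,d\mu}\mu=\Gamma(-s)\,\Gamma(-t)\;\mathbb E\big[Y_+^sY_-^t\big].\tag{6.6}$$

By Theorem 5.1 and Proposition 6.3, the positive continuous functions $Z$ and $W$ have the same finite Mellin transform for all $\tau>|\nu|/2$. So they agree for real $\nu$. Both are entire in $\nu$. ∎

## 7 Consequences

### 7.1 Critical coupling

As $g\uparrow1$, the masses $M_\pm/(1-g)$ converge in probability to a positive multiple of the total masses of the critical chaos of $\pm\varphi$, see [APS] and [Pow, Section 3]. We define $Y_\pm$ at $g=1$ as the limits of $Y_\pm$, and we define $Z$ by (1.2).

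**Corollary 7.1.** *Theorems 5.1 and 6.4 hold for $g=1$.*

*Proof.* By Theorem 3.1, each negative moment of $Y_\pm$ is bounded uniformly in $g$. So for every $N$ the expectation in (1.2) is $O(e^{-N|c|})$ uniformly in $g$. Dominated convergence shows that $Z$ is continuous at $g=1$. The same is true of $W$, hence $Z=W$ at $g=1$.

Proposition 6.3 and (6.6) now give (1.1) for real $s,t<0$. The rest of the proof of Theorem 5.1 applies unchanged. ∎

### 7.2 Free energy

**Corollary 7.2.** *Let $0<g\le1$ and $\Lambda=(g\mu)^{1/(1+g)}$. For fixed $\nu$ and $\mu\to\infty$,*

$$Z(\mu,\nu)=2\pi\sqrt g\;e^{-f_g\Lambda}\big(1+O(\Lambda^{-1})\big),\qquad f_g=\frac{2(1+g)}{g\sqrt\pi}\,\Gamma\Big(\frac{2+g}{2+2g}\Big)\,\Gamma\Big(\frac{1+2g}{2+2g}\Big).$$

*Proof.* Translating $y$ by $2\log\Lambda$ turns (1.3) into $\psi''=(\Lambda^2V+p^2)\psi$ with $V=e^y+e^{-gy}$. The normalizations become

$$\chi_+\sim\sqrt\pi\,(\Lambda^2V)^{-1/4}\exp\big(-2\Lambda e^{y/2}\big),\qquad\chi_-\sim\sqrt{\pi g}\,(\Lambda^2V)^{-1/4}\exp\big(-\tfrac2g\Lambda e^{-gy/2}\big).$$

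The error-control density $V^{-1/4}(V^{-1/4})''-p^2V^{-1/2}$ is integrable on $\mathbb R$. By [Olv, Chapter 6, Theorem 2.1], the Liouville–Green approximations of $\chi_\pm$ and $\chi_\pm'$ therefore hold at $y=0$ with relative error $O(\Lambda^{-1})$. This gives the stated form, with

$$-f_g=\lim_{R\to\infty}\Big(\int_{-R}^R\sqrt V\,dy-2e^{R/2}-\tfrac2g\,e^{gR/2}\Big).$$

After the substitution $u=e^{(1+g)y}$, this limit is Euler's beta integral, continued analytically in its exponents. Its value is

$$\frac1{1+g}\cdot\frac{\Gamma\big(-\frac g{2+2g}\big)\,\Gamma\big(-\frac1{2+2g}\big)}{\Gamma(-\frac12)},$$

which gives the stated formula for $f_g$. ∎

### 7.3 Zeros

**Corollary 7.3.** *Let $0<g\le1$, and let $0<E_1<E_2<\cdots$ be the eigenvalues of $-\partial_y^2+e^y+g^2\mu^2e^{-gy}$ on $L^2(\mathbb R)$. Then*

$$\frac{Z(\mu,\nu)}{Z(\mu,0)}=\prod_{j\ge1}\Big(1+\frac{g^2\nu^2}{4E_j}\Big).$$

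*Proof.* The Wronskian vanishes exactly when $\chi_+$ and $\chi_-$ are proportional, that is, when $-p^2$ is an eigenvalue. At such a point $\partial W/\partial(p^2)=\int\chi_+\chi_-\,dy\ne0$, so the zeros are simple. By (6.5), $W$ has order at most $1/2$ as a function of $p^2$. Hadamard's factorization theorem gives the product. ∎
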